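\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The Beurling--Ahlfors theorem]{The sharp asymptotic constant in the Beurling--Ahlfors theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h:\RR\to\RR$ be a $\rho$-quasisymmetric map and $K(h)$ the least maximal dilatation of its quasiconformal extensions to the upper half-plane. It is known that $K(h)\leq 2\rho-1$. We show that $K(h)\leq\frac{\log 2}{2}\rho+O(\rho^{0.99})$, and that the coefficient $\frac{\log 2}{2}=0.3465\ldots$ cannot be lowered. We obtain the same asymptotics for quasisymmetric maps of the unit circle.
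\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be the upper half-plane and $h:\RR\to\RR$ an increasing homeomorphism. The map $h$ is {\it $\rho$-quasisymmetric} if
$$
\frac1\rho\leq\frac{h(x+t)-h(x)}{h(x)-h(x-t)}\leq\rho
$$
for all $x\in\RR$ and $t>0$. By the theorem of Beurling and Ahlfors, the quasisymmetric maps are exactly the boundary values of the quasiconformal self-maps of $\HH$ that fix $\infty$ (See \cite{BA}).

The {\it extremal dilatation} $K(h)$ is the least maximal dilatation of a quasiconformal extension of $h$. Thus $\frac12\log K(h)$ is the distance from $h$ to the base point of the universal Teichm\"uller space. The best possible quantitative form of the Beurling--Ahlfors theorem is given by the function
$$
K^*(\rho)=\sup\{K(h):\ h \text{ is $\rho$-quasisymmetric}\}.
$$
In this paper, we determine the asymptotic behavior of $K^*(\rho)$ as $\rho\to\infty$.

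The problem of estimating $K^*(\rho)$ goes back to \cite{BA}, where the bound $\rho^2$ is proved. Reed \cite{Reed} obtained the linear bound $8\rho$. Lehtinen lowered it to $2\rho$ in \cite{Leh1} and to $2\rho-1$ in \cite{Leh2}. All these bounds come from the explicit extension of Beurling and Ahlfors. To our knowledge, the coefficient $2$ has not been improved and the best coefficient was not known. We will prove the following.

\begin{theorem}[Asymptotics of the extremal dilatation]
\label{thm:line}
There is an absolute constant $C$ such that, for every $\rho\geq1$,
$$
\frac{\log 2}{2}\,\rho\ \leq\ K^*(\rho)\ \leq\ \frac{\log 2}{2}\,\rho+C\rho^{0.99}.
$$
In particular, $K^*(\rho)/\rho\to\frac{\log2}{2}$ as $\rho\to\infty$.
\end{theorem}

\begin{remark}[Origin of the constant]
\label{remark:constant}
Suppose that $h$ maps a very short interval around $t$ onto an interval of length $M$. Each time the distance from $t$ is doubled, quasisymmetry forces the image to grow by about $M/\rho$ or more at both ends. Hence a half-annulus around $t$ of logarithmic width $\log 2$ corresponds to a half-annulus of logarithmic width at least about $2/\rho$. The ratio of the two widths is $\frac{\log 2}{2}\rho$. The power maps $\mathrm{sign}(x)|x|^{\alpha}$ with small $\alpha$ realize this ratio, and the lower bound is elementary. Power maps and doubling arguments are classical in the study of the growth of $h$ (See \cite{Kel}, \cite{HH}). The content of Theorem \ref{thm:line} is that no arrangement of such intervals, at any number of places and scales, has an asymptotically larger extremal dilatation. We do not find the exact value of $K^*(\rho)$, and we have not optimized the error term.
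\end{remark}

We use moduli and Liouville currents, as in the work of Miyachi and \v Sari\'c \cite{MS} on the limits of Teichm\"uller disks, which builds on the work of Hakobyan and \v Sari\'c \cite{HS1}, \cite{HS2}. To find the exact rate at which moduli and Liouville measures diverge, they cut a domain into pieces whose images are long thin parallelograms. The leading term comes from the short segments orthogonal to the two long sides, and the ends of the pieces contribute only to a lower order.

A similar picture appears here for an arbitrary quasisymmetric map. The thin pieces are now the half-annuli of Remark \ref{remark:constant}, and the radial segments across them give the leading term. The main difficulty is to bound everything else uniformly in $h$. We do so by integrating against the Liouville current of $h$. No extension of $h$ is constructed explicitly.

An orientation preserving homeomorphism $h$ of the unit circle $S^1$ is {\it $\rho$-quasisymmetric} if $|h(I)|\leq\rho|h(J)|$ for any two arcs $I,J$ of equal length with disjoint interiors and a common endpoint. Let $K^*_{S^1}(\rho)$ be the supremum of the extremal dilatations of such maps in the unit disk $\mathbb{D}$.

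\begin{theorem}[Maps of the circle]
\label{thm:circle}
The inequalities of Theorem \ref{thm:line} hold with $K^*_{S^1}(\rho)$ in place of $K^*(\rho)$. The upper bound remains true if the extensions are required to fix $0$.
\end{theorem}

Throughout the paper, $C$ denotes an absolute constant whose value may change from line to line.

\section{Liouville currents of quasisymmetric maps}

An oriented geodesic of $\HH$ is identified with the ordered pair $(x,y)$ of its endpoints. The {\it Liouville measure} on the space of geodesics is $dL=dx\,dy/(x-y)^2$. For $a<b<c<d$, the {\it box} $[a,b]\times[c,d]$ has measure
$$
L([a,b]\times[c,d])=\log\frac{(c-a)(d-b)}{(d-a)(c-b)}.
$$
The {\it Liouville current} $\LL(h)$ is the pull-back of $L$ by $h\times h$ (See \cite{Bon}).

Let $h$ be $\rho$-quasisymmetric. The {\it mass} of a Borel set $E\subset\RR$ is the length $m(E)=|h(E)|$. We write $B(x,r)=[x-r,x+r]$ and $m(x,r)=m(B(x,r))$.

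\begin{lemma}
\label{lem:liouville}
Let $J$ be an interval, $x\in J$ and $r\geq|J|$. Then
$$
\LL(h)\big(J\times\{y:\mathrm{dist}(y,J)\geq r\}\big)\leq2\log\Big(1+3\rho^2\frac{m(J)}{m(x,r)}\Big).
$$
\end{lemma}

\begin{proof}
Let $J_-$ and $J_+$ be the two intervals of length $r$ adjacent to $J$. The left hand side equals $\sum_\pm\log(1+m(J)/m(J_\pm))$. The interval $B(x,r)$ is covered by $J_+$ and its translates by $-r$ and $-2r$. Hence $m(x,r)\leq(1+\rho+\rho^2)m(J_+)$, and the same holds for $J_-$.
\end{proof}

\section{Modulus and Teichm\"uller deformations of polygons}

A {\it metric} is a Borel function $\sigma:\HH\to[0,\infty]$, and $\|\sigma\|_2^2=\iint_\HH\sigma^2$ is its area. The {\it modulus} $\mathrm{mod}(\Gamma)$ of a curve family $\Gamma$ is the infimum of the areas of the metrics in which every curve of $\Gamma$ has length at least one. A $K$-quasiconformal map changes moduli by a factor of at most $K$. For a box $B=[a,b]\times[c,d]$, let $\Gamma_B$ consist of the curves in $\HH$ from $[a,b]$ to $[c,d]$. Then (See \cite{HS2}, \cite[Lemma 4.1]{MS})
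\begin{equation}
\label{eq:mod-liouville}
\mathrm{mod}(\Gamma_B)=\frac1\pi L(B)+O(1)\qquad\text{as }L(B)\to\infty .
\end{equation}

Let $\mathcal{Q}$ be the set of non-zero rational functions $\varphi$ which have only simple real poles and are $O(z^{-4})$ at $\infty$. Put $\|\varphi\|=\iint_\HH|\varphi|$. The length element $|\varphi|^{1/2}|dz|$ defines a finite and continuous path metric $d_\varphi$ on $\HH\cup\RR$.

Let $P\subset\RR$ be a finite set with at least four points. We call the components of $(\RR\cup\{\infty\})\setminus P$ the {\it sides}. Let $f_P$ be a quasiconformal self-map of $\HH$ with the least dilatation $K_P$ among those that agree with $h$ on $P$. We use the following classical facts, valid when $K_P>1$ (See \cite{Str2}, \cite{Str1}).
\begin{itemize}
\item[1.] There are $\varphi,\psi\in\mathcal{Q}$, real on $\RR$, such that $f_P(x+yi)=K_Px+yi$ in the natural parameters of $\varphi$ and $\psi$.
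\item[2.] With finitely many exceptions, the vertical trajectories of $\varphi$ in $\HH$ sweep out finitely many disjoint rectangles. The trajectories in the $j$-th rectangle have the same length $l_j$ and connect the same two sides.
\item[3.] If $x$ lies on one of these two sides and $y$ on the other, then $d_\varphi(x,y)\geq l_j$.
\end{itemize}
The third fact is seen by reflecting in $\RR$. A trajectory in the $j$-th rectangle doubles to a closed trajectory on the sphere punctured at $P$, and a closed trajectory is shortest in its free homotopy class.

A {\it cross-cut} is a rectifiable arc in $\HH$ with both endpoints on $\RR$. We say that a metric $\sigma$ {\it dominates} a function $\delta$ on $\RR\times\RR$ if every cross-cut from $h(x)$ to $h(y)$ has $\sigma$-length at least $\delta(x,y)$. The next lemma is the length-area method in the form that we need.

\begin{lemma}
\label{lem:criterion}
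Let $\Lambda\geq1$. Suppose that for every $\varphi\in\mathcal{Q}$ some metric $\sigma$ with $\|\sigma\|_2^2\leq\Lambda\|\varphi\|$ dominates $d_\varphi$. Then $K(h)\leq\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $K_P>1$, and let $\sigma$ be the metric for the differential $\varphi$ of $f_P$. Let $w_j$ be the width of the $j$-th rectangle, so that $\|\varphi\|=\sum_jw_jl_j$. The vertical trajectories in the image of this rectangle form a family of modulus $K_Pw_j/l_j$.

The maps $f_P$ and $h$ send each side onto the same arc. By the third fact, every trajectory of this family with finite endpoints has $\sigma$-length at least $l_j$. Therefore $\sigma$ gives the image rectangle an area of at least $K_Pw_jl_j$. Summing over $j$ we get $K_P\|\varphi\|\leq\|\sigma\|_2^2$. Thus $K_P\leq\Lambda$ for every $P$.

Take an increasing sequence of sets $P$ with dense union. A subsequence of the maps $f_P$ converges to a $\Lambda$-quasiconformal extension of $h$.
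\end{proof}

\section{Liouville currents and lengths of cross-cuts}

The Liouville current provides dominating metrics, although not with a sharp constant. The following lemma is a version for pseudometrics of Douglas's formula for the Dirichlet integral (See \cite{Dou}).

\begin{lemma}
\label{lem:douglas}
Every continuous pseudometric $\delta$ on $\RR$ is dominated by a metric $\sigma$ with
$$
\|\sigma\|_2^2\leq2\iint_{\RR\times\RR}\delta^2\,d\LL(h).
$$
\end{lemma}

\begin{proof}
After transporting $\delta$ by $h$, we may assume that $h$ is the identity. For $\xi+\eta i\in\HH$ put $a=\xi-\eta$, $b=\xi+\eta$ and
$$
\sigma(\xi+\eta i)=\frac1{2\eta^2}\int_a^b\big(\delta(a,s)+\delta(s,b)\big)\,ds .
$$
Fix $y\in\RR$, let $f=\delta(\cdot,y)$, and let $F(\xi+\eta i)$ be the mean of $f$ over $[a,b]$. Then $F$ is $C^1$ in $\HH$ and has the continuous boundary values $f$. Its partial derivatives are
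$$
\frac1{4\eta^2}\int_a^b\big((f(b)-f(s))\pm(f(s)-f(a))\big)\,ds .
$$
Hence $|\nabla F|\leq\sigma$, and a cross-cut from $x$ to $y$ has $\sigma$-length at least $f(x)-f(y)=\delta(x,y)$. By the Cauchy--Schwarz inequality and $d\xi\,d\eta=\frac12da\,db$,
$$
\|\sigma\|_2^2\leq4\iiint_{a<s<b}\frac{\delta(a,s)^2+\delta(s,b)^2}{(b-a)^3}\,da\,ds\,db=4\iint_{a<s}\frac{\delta(a,s)^2}{(s-a)^2}\,da\,ds .
$$
This is the required bound.
\end{proof}

\section{Proof of the Theorems}

\subsection{Dominating metrics of small area}

Fix an integer $p\geq4$ and set
$$
R=2^p+2,\qquad \eps=1/R .
$$
We will prove

\begin{theorem}
\label{thm:metric}
Let $h$ be $\rho$-quasisymmetric with $\rho\geq2$, and let $\varphi\in\mathcal{Q}$. There are metrics $\sigma_1$ and $\sigma_2$ such that $\sigma_1+\sigma_2$ dominates $d_\varphi$ and
$$
\|\sigma_1\|_2^2\leq(1+CR^{-1/4})\frac{\log2}{2}\,\rho\,\|\varphi\|,\qquad
\|\sigma_2\|_2^2\leq CR^{22}(\log\rho)^2\|\varphi\| .
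$$
\end{theorem}

\noindent
{\bf Proof of Theorem \ref{thm:line}.} Theorem \ref{thm:metric} and Lemma \ref{lem:criterion} give
$$
K(h)\leq\frac{\log2}{2}\rho+C\big(\rho R^{-1/4}+\rho^{1/2}R^{11}\log\rho+R^{22}(\log\rho)^2\big).
$$
If $\rho\geq2^{100}$, we choose $p$ with $2^p\leq\rho^{1/25}<2^{p+1}$, and the error term is $O(\rho^{0.99})$. For smaller $\rho$ the upper bound follows from $K(h)\leq\rho^2$ by enlarging $C$.

For the lower bound we may assume that $\alpha=2/(\rho\log2)$ is less than $1$, because $K^*(\rho)\geq1$. Let $h_\alpha(x)=\mathrm{sign}(x)|x|^\alpha$. We claim that $h_\alpha$ is $\rho$-quasisymmetric. By scaling it is enough to compare the masses of two adjacent intervals of length one.

If their union contains $0$, both intervals lie in $[-2,2]$, and both masses lie between $2^\alpha-1$ and $2$. Otherwise, the masses are $g(x)\geq g(x+1)$ for some $x>0$, where $g(x)=\alpha\int_0^1(x+s)^{\alpha-1}ds$. The function $g$ is log-convex, so that
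$$
\frac{g(x)}{g(x+1)}\leq\frac{g(0)}{g(1)}=\frac1{2^\alpha-1}.
$$
Since $2/(2^\alpha-1)\leq2/(\alpha\log2)=\rho$, the claim follows.

The box $B_s=[-s,-1]\times[1,s]$ has Liouville measure $\log s+O(1)$ as $s\to\infty$, and $h_\alpha$ maps it to $B_{s^\alpha}$. By \eqref{eq:mod-liouville} the ratio of the two moduli tends to $1/\alpha$. Hence $K(h_\alpha)\geq1/\alpha=\frac{\log2}{2}\rho$. \qed

\subsection{Necks}

We fix $h$ and $\varphi$ as in Theorem \ref{thm:metric}, and we first locate the thin pieces. For $k\in\mathbb{Z}$ define
$$
Z_k=\{x\in\RR:\ m(x,R^{k+3})\leq(1+\eps)\,m(x,R^{k-3})\}.
$$
The {\it core} of $x\in Z_k$ is the interval $B(x,R^{k-3})$. By definition,
\begin{equation}
\label{eq:core}
m(E)\leq\eps\,m(x,R^{k-3})\quad\text{if } x\in Z_k \text{ and } E\subset B(x,R^{k+3})\setminus B(x,R^{k-3}).
\end{equation}

\begin{lemma}
\label{lem:cores}
Let $s\in Z_j$ and $t\in Z_l$, where $j\leq l$ and $|s-t|>2R^{l-3}$. Then $|s-t|>\frac12R^{j+3}$. If in addition $|s-t|\leq\frac12R^{l+3}$, then $m(s,R^{j-3})\leq\eps\,m(t,R^{l-3})$.
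\end{lemma}

\begin{proof}
The two cores are disjoint. If $|s-t|\leq\frac12R^{l+3}$, the core of $s$ lies in $B(t,R^{l+3})$, and \eqref{eq:core} gives the second statement. If $|s-t|\leq\frac12R^{j+3}$, then also the core of $t$ lies in $B(s,\frac32|s-t|)\subset B(s,R^{j+3})$. Each core would then have at most $\eps$ times the mass of the other, which is impossible.
\end{proof}

Let $E_k$ be a maximal subset of $Z_k$ whose points are more than $2R^{k-3}$ apart. By Lemma \ref{lem:cores} they are more than $\frac12R^{k+3}$ apart. Every $x\in Z_k$ is within $2R^{k-3}$ of a unique point $t_k(x)\in E_k$.

A {\it neck of level $k$} is a pair $N=(t,t')\in E_k\times E_{k+1}$ with $|t-t'|\leq R^{k-1}$. The level is regarded as a part of the data. The inner interval, the outer interval and the mass of $N$ are
$$
I_N=B(t,R^k),\qquad I_N'=B(t',R^{k+1}),\qquad M_N=m(I_N).
$$
The outer intervals of distinct necks of level $k$ are more than $R^{k+2}$ apart. If $x\in Z_k\cap Z_{k+1}$, then $(t_k(x),t_{k+1}(x))$ is a neck whose inner interval contains $x$.

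The next lemma is the only place where the exact form of the quasisymmetry condition matters.

\begin{lemma}
\label{lem:width}
Each of the two components of $I_N'\setminus I_N$ has mass at least
$$
w_N=\frac{p\,M_N}{(1+\eps)\rho}.
$$
Moreover, $M_N/\rho\leq w_N\leq\eps M_N$.
\end{lemma}

\begin{proof}
Let $r_i=2^i(R^k+R^{k-3})-R^{k-3}$. Then $r_0=R^k$ and $r_p\leq(R-1)R^k$, so that $[t+r_0,t+r_p]\subset I_N'$. The interval $[t+r_i,t+r_{i+1}]$ is adjacent to $[t-R^{k-3},t+r_i]$ and has the same length. The latter interval contains the core of $t$, whose mass is at least $M_N/(1+\eps)$. Summing over $i=0,\ldots,p-1$ gives the bound for the right component. The left component is treated in the same way. The inequality $w_N\leq\eps M_N$ now follows from \eqref{eq:core}, and $w_N\geq M_N/\rho$ because $p\geq4$.
\end{proof}

We attach two regions to a neck $N=(t,t')$ of level $k$. The first lies in the domain of $\varphi$. Let $\kappa=(t'-t)/(R^{k+1}-R^k)$, so that $|\kappa|\leq\eps$, and put
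$$
z_N(r,\theta)=t+\kappa(r-R^k)+re^{i\theta}.
$$
For $R^k\leq r\leq R^{k+1}$ these are nested semicircles, which interpolate between the semicircles over $I_N$ and over $I_N'$. The {\it sector} of $N$ is
$$
\Sigma_N=\{z_N(r,\theta):\ R^k<r<R^{k+1},\ \eps<\theta<\pi-\eps\}.
$$

The second region lies in the target. It is the open half-annulus $A_N\subset\HH$ centered at the midpoint of $h(I_N)$, with radii $M_N/2$ and $M_N/2+w_N$. By Lemma \ref{lem:width} it lies between the semicircles over $h(I_N)$ and over $h(I_N')$.

\begin{lemma}
\label{lem:position}
The sectors of distinct necks are disjoint. If the half-annuli of two distinct necks meet, then the mass of one neck is at most $2\eps$ times the mass of the other.
\end{lemma}

\begin{proof}
Let $N_1\neq N_2$ have levels $k\leq l$. If $I'_{N_1}\cap I'_{N_2}=\emptyset$ or $I'_{N_1}\subset I_{N_2}$, then the sectors are disjoint and so are the half-annuli. Assume that neither holds. Then $k<l$. Let $s\in E_{k+1}$ be the center of $I_{N_1}'$ and $t\in E_l$ the center of $I_{N_2}$. Since the outer intervals meet, $|s-t|\leq\frac12R^{l+3}$.

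If $|s-t|\leq2R^{l-3}$, then either $l=k+1$ and $s=t$, or $l\geq k+2$. In both cases $I'_{N_1}\subset I_{N_2}$, which we have excluded. Hence Lemma \ref{lem:cores} applies with $j=k+1$. It gives $|s-t|>\frac12R^{k+4}$ and
$$
M_{N_1}\leq m(s,R^{k+1})\leq(1+\eps)\,m(s,R^{k-2})\leq2\eps M_{N_2}.
$$
A point $z\in\Sigma_{N_1}$ satisfies $|z-s|<R^{k+1}$, and therefore $\im z\leq4R^{-3}|z-t|$. A point $z\in\Sigma_{N_2}$ satisfies $\im z\geq\frac{\sin\eps}{1+\eps}|z-t|\geq\frac1{2R}|z-t|$. Thus the sectors are disjoint.
\end{proof}

\subsection{Proof of Theorem \ref{thm:metric}}

Let $\mathcal{U}$ be the set of functions $U=d_\varphi(\cdot,q)$ with $q\in\RR$. For $t\in E_k$, let $U(t,k)$ be the mean of $U(t+R^ke^{i\theta})$ over $\eps<\theta<\pi-\eps$. For a neck $N=(t,t')$ of level $k$, set
$$
\Delta_N(U)=U(t',k+1)-U(t,k),\qquad D_N=\sup_{U\in\mathcal{U}}|\Delta_N(U)| .
$$
We have $|\partial z_N/\partial r|\leq1+\eps$, and the Jacobian of $z_N$ is $r(1+\kappa\cos\theta)\geq(1-\eps)r$. Integrating along the segments on which $\theta$ is constant gives
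$$
D_N\leq\frac{1+\eps}{\pi-2\eps}\int_\eps^{\pi-\eps}\int_{R^k}^{R^{k+1}}|\varphi(z_N(r,\theta))|^{1/2}\,dr\,d\theta .
$$
By the Cauchy--Schwarz inequality and the disjointness of the sectors,
\begin{equation}
\label{eq:D}
D_N^2\leq(1+C\eps)\frac{\log R}{\pi}\iint_{\Sigma_N}|\varphi|,\qquad
\sum_ND_N^2\leq(1+C\eps)\frac{p\log2}{\pi}\|\varphi\| .
\end{equation}

Let $\chi_N$ be the continuous function on $\HH\cup\RR$ which equals $1$ on the half-disk enclosed by $A_N$, equals $0$ beyond $A_N$, and is linear in the radius on $A_N$. Let $\sigma_N$ equal $1/w_N$ on $A_N$ and $0$ elsewhere. This metric gives length one to the segments orthogonal to the two long sides of $A_N$. Its area is
\begin{equation}
\label{eq:area}
\|\sigma_N\|_2^2=\frac\pi2\cdot\frac{M_N+w_N}{w_N}\leq(1+\eps)^2\frac{\pi\rho}{2p}.
\end{equation}
It dominates the pseudometric
$$
e_N(x,y)=|\chi_N(h(x))-\chi_N(h(y))| .
$$

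\begin{proposition}
\label{prop:main}
The metric $\sigma_1=\sum_ND_N\sigma_N$ satisfies
$$
\|\sigma_1\|_2^2\leq(1+C\eps^{1/4})\frac{\log2}{2}\,\rho\,\|\varphi\| .
$$
\end{proposition}

\begin{proof}
By \eqref{eq:D} and \eqref{eq:area} it is enough to show that
\begin{equation}
\label{eq:orth}
\|\sigma_1\|_2^2\leq(1+C\eps^{1/4})\sum_ND_N^2\|\sigma_N\|_2^2 .
\end{equation}
To account for the overlaps of the half-annuli, we use the weights
$$
\omega_N(\zeta)=\min\Big\{1,\Big(\frac{\im\zeta}{\sqrt\eps\,M_N}\Big)^{1/2}\Big\}.
$$
Fix $\zeta\in\HH$. A neck with $\zeta\in A_N$ has $M_N\geq\im\zeta$. By Lemma \ref{lem:position} these necks can be listed as $N_0,N_1,\ldots$ with $M_{N_i}\geq(2\eps)^{-i}\im\zeta$. Hence
$$
\sum_i\omega_{N_i}(\zeta)\leq1+\sum_{i\geq1}\eps^{-1/4}(2\eps)^{i/2}\leq1+C\eps^{1/4},
$$
and the Cauchy--Schwarz inequality gives
$$
\sigma_1^2\leq(1+C\eps^{1/4})\sum_ND_N^2\,\sigma_N^2/\omega_N .
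$$
In the polar coordinates of $A_N$ we have $\im\zeta\geq\frac12M_N\sin\theta$, so that $1/\omega_N\leq1+2\eps^{1/4}(\sin\theta)^{-1/2}$. The mean of $1/\omega_N$ over $A_N$ is therefore at most $1+C\eps^{1/4}$. This proves \eqref{eq:orth}.
\end{proof}

We now remove from each $U\in\mathcal{U}$ the part that is accounted for by $\sigma_1$. For $x,y\in\RR$ define
$$
U^\sharp(x)=U(x)+\sum_N\Delta_N(U)\chi_N(h(x)),\qquad
\delta(x,y)=\sup_{U\in\mathcal{U}}|U^\sharp(x)-U^\sharp(y)| .
$$
The functions $\chi_N\circ h$ of one level have disjoint and locally finite supports. Since $\varphi\in\mathcal{Q}$, the integral of $|\varphi|$ over a sector of level $k$ is $O(R^{-|k|})$, with a constant depending on $\varphi$ and $R$. By \eqref{eq:D}, the series above and the series $\sum_ND_Ne_N$ converge uniformly when summed level by level. Since $\delta\leq d_\varphi+\sum_ND_Ne_N$, it follows that $\delta$ is a continuous pseudometric. Taking $U=d_\varphi(\cdot,y)$, we also get
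\begin{equation}
\label{eq:split}
d_\varphi(x,y)\leq\sum_ND_Ne_N(x,y)+\delta(x,y).
\end{equation}

The following estimate of the remainder is the main step.

\begin{proposition}
\label{prop:remainder}
We have $\iint\delta^2\,d\LL(h)\leq CR^{22}(\log\rho)^2\|\varphi\|$.
\end{proposition}

Theorem \ref{thm:metric} follows from Propositions \ref{prop:main} and \ref{prop:remainder}. Indeed, let $\sigma_2$ be the metric that Lemma \ref{lem:douglas} gives for $\delta$. Then $\sigma_1+\sigma_2$ dominates $d_\varphi$ by \eqref{eq:split}.

We divide the proof of Proposition \ref{prop:remainder} into three lemmas. An {\it $R$-adic interval} is an interval $I=[\nu R^j,(\nu+1)R^j)$ with $\nu,j\in\mathbb{Z}$. Let $I_j(x)$ be the one of length $R^j$ that contains $x$. With $c_I$ the center of $I$, put
$$
W_I=\{z:\ |\mathrm{Re}\,z-c_I|\leq R^7|I|,\ |I|\leq\im z\leq R^7|I|\},\qquad
a(I)=3R^7|I|\max_{W_I}|\varphi|^{1/2}.
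$$
The oscillation of any $U\in\mathcal{U}$ on the rectangle $W_I$ is at most $a(I)$. By the mean value inequality, $a(I)^2$ is at most $CR^{14}$ times the integral of $|\varphi|$ over the $\frac12|I|$-neighborhood of $W_I$. A point lies in at most $CR^7$ of these neighborhoods. Hence
\begin{equation}
\label{eq:a}
\sum_Ia(I)^2\leq CR^{21}\|\varphi\| .
\end{equation}

We call an $R$-adic interval $I$ {\it active} if
$$
m(x,R^9|I|)\geq(1+\eps)\,m(x,|I|)\qquad\text{for all }x\in I .
$$
For $x\neq y$ let $n=n(x,y)$ be the integer with $2R^n\leq|x-y|<2R^{n+1}$, and define
\begin{align*}
S(x,y)&=\sum\{a(I):\ I\text{ is active},\ x\in I,\ 2|I|\leq|x-y|\},\\
Q(x,y)&=\sum\{D_Ne_N(x,y):\ N\text{ has level at least }n\}.
\end{align*}

\begin{lemma}
\label{lem:pointwise}
For $x\neq y$,
$$
\delta(x,y)\leq2S(x,y)+2S(y,x)+a(I_{n-4}(x))+Q(x,y).
$$
\end{lemma}

\begin{proof}
Fix $U\in\mathcal{U}$. Let $u_k(x)=U(t_k(x),k)$ if $x\in Z_k$, and let $u_k(x)=U(x+R^ki)$ otherwise. By continuity $u_k(x)\to U(x)$ as $k\to-\infty$. Let $v_k(x)$ be the sum of $\Delta_N(U)\chi_N(h(x))$ over the necks of level $k$. It has at most one non-zero term, and for that term $x\in I_N'$. We have
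\begin{equation}
\label{eq:telescope}
U^\sharp(x)=u_n(x)+\sum_{k<n}\big[v_k(x)-(u_{k+1}(x)-u_k(x))\big]+\sum_{k\geq n}v_k(x).
\end{equation}

Suppose that $x\in Z_k\cap Z_{k+1}$. Then $N=(t_k(x),t_{k+1}(x))$ is a neck with $\chi_N(h(x))=1$, and the $k$-th bracket in \eqref{eq:telescope} vanishes.

Suppose that $x\notin Z_k\cap Z_{k+1}$. Then $m(x,R^{k+4})>(1+\eps)m(x,R^{k-3})$. Let $I=I_{k-4}(x)$. For $x'\in I$ we have $B(x',|I|)\subset B(x,R^{k-3})$ and $B(x',R^9|I|)\supset B(x,R^{k+4})$, so that $I$ is active. All points at which $U$ is evaluated in $v_k(x)$, $u_k(x)$ and $u_{k+1}(x)$ lie in $W_I$. Hence the $k$-th bracket has absolute value at most $2a(I)$.

The first sum in \eqref{eq:telescope} is therefore bounded by $2S(x,y)$. The corresponding sum for $y$ is bounded by $2S(y,x)$. Both $u_n(x)$ and $u_n(y)$ are values or means of $U$ in $W_{I_{n-4}(x)}$, so they differ by at most $a(I_{n-4}(x))$. The last sums for $x$ and for $y$ differ by at most $Q(x,y)$.
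\end{proof}

The next lemma is a Carleson embedding on a tree (See \cite{ARS}). We prove it by squaring the kernel, as in the Vinogradov--Senichkin test (See \cite{Nik}). Its constant is only logarithmic in $\rho$ because $S$ omits the scales at which the mass does not decay.

\begin{lemma}
\label{lem:S}
We have $\iint S^2\,d\LL(h)\leq CR(\log\rho)^2\sum_Ia(I)^2$.
\end{lemma}

\begin{proof}
All intervals in this proof are active. By monotone convergence we may replace all but finitely many of the numbers $a(I)$ by zero. For $J\subseteq I$ put
$$
G(I,J)=\LL(h)\big(\{(x,y):\ x\in J,\ |x-y|\geq2|I|\}\big).
$$
Let $V(J)=\sum_{I\supseteq J}G(I,J)a(I)$ and $X=\sum_Ja(J)V(J)$. Expanding the square gives $\iint S^2d\LL(h)\leq2X$.

Let $d(I,J)$ be the number of active intervals $J'$ with $J\subseteq J'\subsetneq I$. Fix $x\in J$. Along the chain of active intervals from $J$ to $I$, nine steps multiply the length by at least $R^9$. They therefore multiply $m(x,|J'|)$ by at least $1+\eps$. Since $m(J)\leq m(x,|J|)$, Lemma \ref{lem:liouville} with $r=|I|$ gives
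$$
G(I,J)\leq g(d(I,J)),\qquad\text{where}\quad g(d)=2\log\big(1+3\rho^2(1+\eps)^{-\lfloor d/9\rfloor}\big).
$$
In particular $X$ is finite. Also
$$
\lambda:=\sum_{d\geq0}g(d)\leq CR(\log\rho)^2 ,
$$
because the first $CR\log\rho$ terms are each at most $C\log\rho$, and the others have a sum of at most $CR$.

Let $I'\supseteq I$. The intervals $J\subseteq I$ with a given value of $d(I,J)$ are pairwise disjoint, so the sum of $G(I',J)$ over them is at most $G(I',I)$. Consequently
\begin{align*}
\sum_JV(J)^2&\leq2\sum_{I'\supseteq I}a(I')a(I)\sum_{J\subseteq I}G(I',J)G(I,J)\\
&\leq2\lambda\sum_{I'\supseteq I}a(I')a(I)G(I',I)=2\lambda X .
\end{align*}
The Cauchy--Schwarz inequality gives $X^2\leq2\lambda X\sum_Ja(J)^2$, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:Q}
We have $\iint Q^2\,d\LL(h)\leq C(\log\rho)^2\sum_ND_N^2$.
\end{lemma}

\begin{proof}
Fix $x\neq y$, and consider a neck $N=(t,t')$ of level $k\geq n$ with $e_N(x,y)\neq0$. The segment between $x$ and $y$ meets $I_N'\setminus I_N$ and is shorter than $2R^{n+1}$. Hence there is at most one such neck of each level, and
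$$
M_N\leq m(x,R^{k+2}).
$$
If $k\geq n+3$, then $B(x,R^{k-1})$ contains $y$, lies in $B(t,R^{k+3})$ and misses the core of $t$. By \eqref{eq:core},
$$
|h(x)-h(y)|\leq m(x,R^{k-1})\leq\eps M_N .
$$
List these necks as $N_0,N_1,\ldots$ by increasing level. The two inequalities give $M_{N_i}\leq\eps M_{N_{i+3}}$, and then $|h(x)-h(y)|\leq\eps^{\lfloor i/3\rfloor}M_{N_i}$ for $i\geq3$. The function $\chi_N$ has Lipschitz constant $1/w_N\leq\rho/M_N$. Thus $e_{N_i}(x,y)\leq\min\{1,\rho\,\eps^{\lfloor i/3\rfloor}\}$ for all $i$, and $\sum_ie_{N_i}(x,y)^{1/2}\leq C\log\rho$. By the Cauchy--Schwarz inequality,
$$
Q^2\leq C\log\rho\sum_ND_N^2\,e_N^{3/2}.
$$

On $\RR$ the function $\chi_N$ has total variation $2$ and integral at most $2M_N$. For $s>0$ this gives
$$
\int_\RR|\chi_N(\xi+s)-\chi_N(\xi)|^{3/2}d\xi\leq\min\{2s,4M_N\}\min\{1,s/w_N\}^{1/2}.
$$
We multiply by $2/s^2$ and integrate over $s>0$ to obtain
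$$
\iint e_N^{3/2}\,d\LL(h)\leq C\Big(1+\log\frac{M_N}{w_N}\Big)\leq C\log\rho .
$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remainder}]
If $I=I_{n-4}(x)$, then $\mathrm{dist}(y,I)\geq|I|$. Lemma \ref{lem:liouville} gives
$$
\iint a(I_{n-4}(x))^2\,d\LL(h)\leq2\log(1+3\rho^2)\sum_Ia(I)^2 .
$$
The current $\LL(h)$ is symmetric in $x$ and $y$. By Lemmas \ref{lem:pointwise}, \ref{lem:S} and \ref{lem:Q},
$$
\iint\delta^2\,d\LL(h)\leq C(\log\rho)^2\Big(R\sum_Ia(I)^2+\sum_ND_N^2\Big).
$$
It remains to apply \eqref{eq:a} and \eqref{eq:D}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:circle}}

Let $h$ be a $\rho$-quasisymmetric map of $S^1$, and lift it to $\tilde h:\RR\to\RR$ by $h(e^{ix})=e^{i\tilde h(x)}$. Then $\tilde h$ is $(\rho+1)$-quasisymmetric (See \cite{Krz}). Indeed, consider two adjacent intervals of length $\ell$. If $\ell\leq\pi$, the ratio of their masses is at most $\rho$. If $\pi<\ell\leq2\pi$, both masses lie between $2\pi/(1+\rho)$ and $2\pi$. If $\ell>2\pi$, the ratio is at most $2$.

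Let $f$ be extremal among the quasiconformal extensions of $h$ that fix $0$. The covering $z\mapsto e^{iz}$ of $\mathbb{D}\setminus\{0\}$ by $\HH$ is regular and has a cyclic covering group. The lift of an extremal quasiconformal map to such a covering is again extremal (See \cite{Oht}, \cite{McM}). Hence the dilatation of $f$ equals $K(\tilde h)\leq K^*(\rho+1)$, and Theorem \ref{thm:line} gives the upper bound.

For the lower bound we again assume that $\alpha=2/(\rho\log2)<1$. Let $h(e^{ix})=e^{i\pi h_\alpha(x/\pi)}$ for $|x|\leq\pi$. After division by a constant, the density of $m$ is $\alpha\,\mathrm{dist}(x,2\pi\mathbb{Z})^{\alpha-1}$. Consider two adjacent intervals of length $\ell\leq\pi$.

If their union meets $2\pi\mathbb{Z}$, both masses lie between $(2^\alpha-1)\ell^\alpha$ and $2\ell^\alpha$. Otherwise we may assume that the union lies in $(0,2\pi)$, where the density is the maximum of $h_\alpha'(x)$ and $h_\alpha'(2\pi-x)$. For each of these two densities the ratio of the masses is at most $1/(2^\alpha-1)$, by the proof of Theorem \ref{thm:line}. For their maximum it is then at most $2/(2^\alpha-1)$. Thus $h$ is $\rho$-quasisymmetric.

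As $s\to\infty$, the box formed by the two arcs $\{e^{\pm ix}:1/s\leq x\leq1\}$ has Liouville measure $\log s+O(1)$, and its image has measure $\alpha\log s+O(1)$. By \eqref{eq:mod-liouville} and conformal invariance, $K(h)\geq1/\alpha=\frac{\log2}{2}\rho$. \qed

\begin{thebibliography}{99}

\bibitem{ARS} N. Arcozzi, R. Rochberg and E. Sawyer, {\it Carleson measures for analytic Besov spaces}, Rev. Mat. Iberoamericana 18 (2002), 443--510.

\bibitem{BA} A. Beurling and L. Ahlfors, {\it The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956), 125--142.

\bibitem{Bon} F. Bonahon, {\it The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988), 139--162.

\bibitem{Dou} J. Douglas, {\it Solution of the problem of Plateau}, Trans. Amer. Math. Soc. 33 (1931), 263--321.

\bibitem{HS1} H. Hakobyan and D. \v Sari\'c, {\it Limits of Teichm\"uller geodesics in the universal Teichm\"uller space}, Proc. London Math. Soc. 116 (2018), 1599--1628.

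\bibitem{HS2} H. Hakobyan and D. \v Sari\'c, {\it Vertical limits of graph domains}, Proc. Amer. Math. Soc. 144 (2016), 1223--1234.

\bibitem{HH} W. K. Hayman and A. Hinkkanen, {\it Distortion estimates for quasisymmetric functions}, Ann. Univ. Mariae Curie-Sk\l odowska Sect. A 36/37 (1982/83), 51--67.

\bibitem{Kel} J. A. Kelingos, {\it Boundary correspondence under quasiconformal mappings}, Michigan Math. J. 13 (1966), 235--249.

\bibitem{Krz} J. G. Krzy\.z, {\it Quasicircles and harmonic measure}, Ann. Acad. Sci. Fenn. Ser. A I Math. 12 (1987), 19--24.

\bibitem{Leh1} M. Lehtinen, {\it The dilatation of Beurling--Ahlfors extensions of quasisymmetric functions}, Ann. Acad. Sci. Fenn. Ser. A I Math. 8 (1983), 187--191.

\bibitem{Leh2} M. Lehtinen, {\it Remarks on the maximal dilatation of the Beurling--Ahlfors extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 9 (1984), 133--139.

\bibitem{McM} C. McMullen, {\it Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. 97 (1989), 95--127.

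\bibitem{MS} H. Miyachi and D. \v Sari\'c, {\it Convergence of Teichm\"uller deformations in the universal Teichm\"uller space}, arXiv:1810.02421.

\bibitem{Nik} N. K. Nikol'ski\u\i, {\it Treatise on the shift operator}, Springer-Verlag, Berlin, 1986.

\bibitem{Oht} H. Ohtake, {\it Lifts of extremal quasiconformal mappings of arbitrary Riemann surfaces}, J. Math. Kyoto Univ. 22 (1982), 191--200.

\bibitem{Reed} T. J. Reed, {\it Quasiconformal mappings with given boundary values}, Duke Math. J. 33 (1966), 459--464.

\bibitem{Str1} K. Strebel, {\it Quadratic differentials}, Springer-Verlag, Berlin, 1984.

\bibitem{Str2} K. Strebel, {\it On the dilatation of extremal quasiconformal mappings of polygons}, Comment. Math. Helv. 74 (1999), 143--149.

\end{thebibliography}

\end{document}
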